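# Weak Zero-Knowledge with Any Number of Rounds Implies One-Way Functions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study zero-knowledge arguments with large completeness, soundness and zero-knowledge errors. When the three errors sum to 1, every NP language has such an argument for trivial reasons. Assuming that NP is hard in the worst case, we show that arguments for NP with any constant errors of sum less than 1 imply one-way functions. The protocols may have polynomially many rounds and private coins, and need only be honest-verifier zero-knowledge. This threshold was previously known for constant-round public-coin protocols. When the sum is $1-1/\mathrm{poly}(n)$, our reduction is polynomial for constantly many rounds and quasi-polynomial in general.

We treat cheating as a multi-stage stochastic program, with an inverter of the simulator serving as a conditional sampler. Policy iteration is run hypothetically on all transcripts and evaluated only along the one that occurs. For constant errors, the number of iterations does not depend on the number of rounds.

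## 1 Introduction

Zero-knowledge protocols for NP can be built from one-way functions (Goldreich et al., 1991; Naor, 1991; Håstad et al., 1999). Conversely, such protocols imply one-way functions if their errors are negligible and NP is hard in the worst case (Ostrovsky and Wigderson, 1993; Hirahara and Nanashima, 2024). In this work, we ask how large the errors can be before the converse fails.

Write $\epsilon_c,\epsilon_s,\epsilon_z$ for the completeness, soundness and zero-knowledge errors, and define the *gap*
$$\Gamma=1-\epsilon_c-\epsilon_s-\epsilon_z .$$
A gap of zero has no cryptographic content. The verifier can accept outright with probability $\epsilon_s$, reject outright with probability $\epsilon_c$, and otherwise ask for the witness. Plain repetition does not turn a positive gap into negligible errors, because it increases $\epsilon_z$.

We show that every constant gap suffices, whatever the number of rounds. From an inverter of the simulator we construct a cheating prover and a test on views, which we call the *monitor*. Simulated views almost always pass the monitor. No prover can convince the verifier and pass the monitor much more often than our cheating prover convinces the verifier. On true statements, the cheating prover therefore succeeds with probability close to $1-\epsilon_c-\epsilon_z$. On false statements it succeeds with probability at most $\epsilon_s$, so running it decides the language.

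### 1.1 Existing results and comparison

Table 1 lists the conditions under which zero-knowledge for NP and worst-case hardness of NP imply one-way functions.

| Result | Rounds | Verifier's coins | Errors | Reduction |
|---|---|---|---|---|
| Hirahara and Nanashima (2024) | any | private | negligible | polynomial |
| Chatterjee et al. (2026) | $t$ messages | public | $\epsilon_c+\epsilon_s+(t-1)\epsilon_z<1$ | polynomial |
| Chakraborty et al. (2026) | constant | public | sum bounded away from 1 | polynomial |
| Theorem 3, regime (A) | any | private | $\Gamma=\Omega(1)$ | polynomial |
| Theorem 3, regime (B) | constant | private | $\Gamma\ge1/\mathrm{poly}(n)$ | polynomial |
| Theorem 3, regime (C) | any | private | $\Gamma\ge1/\mathrm{poly}(n)$ | quasi-polynomial |

*Table 1: Regime (C) assumes hardness and security against quasi-polynomial circuits.*

**Simulation-based provers.** Ostrovsky (1991) and Ostrovsky and Wigderson (1993) sample each prover message from the simulator, conditioned on the transcript so far. We use this strategy as a starting point. The step from auxiliary-input to ordinary one-way functions follows Hirahara and Nanashima (2024).

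**Large errors.** The closest works are Chakraborty et al. (2026) and Chatterjee et al. (2026). Both reach the threshold for non-interactive protocols, and the first also reaches it for constant-round public-coin protocols. The second poses the improvement of the error parameters for super-constant rounds as an open problem. Its condition forces $\epsilon_z$ to vanish as the number of rounds grows.

**Hypothetical iterations.** Our main tool comes from Zhang and Jaillet (2025), who study multi-stage stochastic programming. They define mirror descent on the whole policy space, and compute only the part needed on the realized history by a recursion that uses a conditional sampler. The depth of this recursion is the number of iterations, whereas in sparse sampling it is the horizon (Kearns et al., 2002). At constant depth their total error is linear in the horizon. We need a small total error at every history, so we use a different iteration.

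**Other related works.** Berman et al. (2018) use a recursion of constant depth over an inverter to attack coin-flipping protocols. Entropy-regularized policy iteration is standard (Geist et al., 2019), as is the interpretation of policy iteration as Newton's method (Puterman and Brumelle, 1979). The monitor is related to martingale duality in stochastic control (Rogers, 2002; Brown et al., 2010). Our treatment of private coins uses hashing in the manner of Goldwasser and Sipser (1986) and Impagliazzo and Levin (1990).

### 1.2 Contributions

**The threshold for constant errors.** We prove the implication for all constant errors of sum less than 1, with no restriction on rounds or coins (Theorem 3).

**Certificates for games with many rounds.** We construct a value table that both guides a prover and bounds the success of all provers passing the monitor. Its cost is polynomial in the number of rounds at constant accuracy, and quasi-polynomial at inverse-polynomial accuracy (Theorem 1).

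**Private coins.** We replace a private-coin verifier by a process that can be sampled at every transcript, including those on which the inverter fails (Section 5.2).

We do not obtain a polynomial reduction when the gap tends to zero and the number of rounds is unbounded. In that case we prove only the quasi-polynomial bound.

## 2 Setup

### 2.1 Protocols and errors

The common input $x$ has length $n$, and the verifier has coins $r\in\{0,1\}^m$. In round $t=1,\dots,T$, the prover sends $a_t$. The verifier replies with $b_t$, a polynomial-time function of $x,r,a_1,\dots,a_t$. The message $a_1$ may be empty, and $b_T\in\{0,1\}$ is the decision. The quantities $m$, $T$ and the message lengths are polynomial in $n$. The *view* is $(r,a_1,\dots,a_T)$, and it determines the transcript.

**Notations.** A *node* of depth $t$ is a sequence $u=(a_1,b_1,\dots,a_t,b_t)$, and $\varnothing$ is the root. Along a given transcript, $u_t$ is the node of depth $t$. The set of coins consistent with $u$ is $C(u)$. We write TV for total variation distance.

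We consider three regimes.

- **(A)** $\Gamma$ is at least a positive constant.
- **(B)** $T$ is constant and $\Gamma\ge1/\mathrm{poly}(n)$.
- **(C)** $\Gamma\ge1/\mathrm{poly}(n)$.

A circuit is *efficient* if it has polynomial size in regimes (A) and (B), or size $2^{\mathrm{polylog}\,n}$ in regime (C).

**Definition 1.** A protocol is an *honest-verifier zero-knowledge argument* for a language $\mathcal L$ if there is a probabilistic polynomial-time simulator $\mathsf{Sim}$ such that, for every efficient size bound and all large $n$:

1. for $x\in\mathcal L$, the honest prover is accepted with probability at least $1-\epsilon_c$;
2. for $x\notin\mathcal L$, no prover of that size is accepted with probability above $\epsilon_s$;
3. for $x\in\mathcal L$, no circuit of that size distinguishes the honest view from $\mathsf{Sim}(x)$ with advantage above $\epsilon_z$.

A language is *hard* if every efficient circuit family fails to decide it at all but finitely many input lengths. In regimes (A) and (B), this means $\mathcal L\notin\mathrm{ioP/poly}$.

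### 2.2 Inverters

A *family* $f_x$ is a polynomial-time function of $x$ and of a string $\omega$ of length $\mathrm{poly}(n)$. Inversion probabilities refer to a uniform $\omega$.

A family is *auxiliary-input one-way* if, for every efficient circuit family and all large $n$, there is an $x\in\{0,1\}^n$ for which the circuit, given $x$, inverts $f_x$ with probability less than $1/2$. The constant is immaterial (Yao, 1982). Ordinary one-way functions are required to be secure against polynomial-size circuits at all large lengths.

An algorithm $\mathsf{Inv}$ is an *$\eta$-sampler* for $f_x$ if $(\mathsf{Inv}(f_x(\omega)),f_x(\omega))$ is within TV distance $\eta$ of $(\omega,f_x(\omega))$. We use two classical black-box reductions, which apply to each sufficiently long $x$ separately.

**Fact 1** (Impagliazzo and Luby, 1989; Yao, 1982). *For every family $f_x$ and polynomial $p$, there are a family $\varphi_x$ and a probabilistic polynomial-time oracle algorithm $\mathsf{Inv}$ with the following property. If $I$ inverts $\varphi_x$ with probability at least $1/2$, then $\mathsf{Inv}^I$, given $x$, is a $1/p(n)$-sampler for $f_x$.*

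**Fact 2** (Håstad et al., 1999; Yao, 1982). *For every family $\varphi_x$, there is a family $G_x:\{0,1\}^{\ell(n)}\to\{0,1\}^{\ell'(n)}$, with $\ell'$ strictly increasing and $\ell'(n)\ge n+\ell(n)+3$, that has the following property. Given $x$ and any oracle distinguishing the output of $G_x$ from uniform with advantage at least $1/2$, a probabilistic polynomial-time algorithm inverts $\varphi_x$ with probability at least $1/2$.*

### 2.3 Outline

- Section 3 defines certificates for an abstract game and analyzes a hypothetical iteration.
- Section 4 evaluates the iteration online and constructs the certificates.
- Section 5 turns a protocol into a game and derives one-way functions.
- Appendix A contains the proofs.

## 3 Policy iteration: a deterministic perspective

### 3.1 Games and certificates

A *game* is played on the nodes and an additional state $\bot$. The nodes of depth $T$ and $\bot$ are *terminal*. At a non-terminal node $u$, the prover chooses $a$. The next state is drawn from a kernel $q(\cdot\mid u,a)$, supported on $\bot$ and the nodes $(u,a,b)$. The payoff is $R=b_T$ at depth $T$, and $R=0$ at $\bot$.

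The game also has a *reference kernel* $\nu(\cdot\mid u)$ on prover messages. A *$\nu$-path* is any random transcript in which each $a_t$ has law $\nu(\cdot\mid u_{t-1})$ given the past. The replies $b_t$ on a $\nu$-path are arbitrary. This freedom matters because a simulator may bias the verifier's messages.

A *table* is a real function on states. For a table $W$, define the *gain* of a message and the cumulative gain by
$$g_W(u,a)=\mathbb E_{u'\sim q(\cdot\mid u,a)}W(u')-W(u),\qquad S_t=\sum_{i\le t}g_W(u_{i-1},a_i).$$

**Definition 2.** A *$\gamma$-certificate* consists of a table $W$ with values in $[-\gamma,2]$, equal to $R$ at terminal states, and a prover algorithm $\Pi$, such that:

1. the expected payoff of $\Pi$ is at least $W(\varnothing)-\gamma$;
2. on every $\nu$-path, $\Pr[\max_tS_t>\gamma]\le\gamma$.

**Lemma 1.** *Given a $\gamma$-certificate, every prover in the game satisfies*
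$$\Pr[R=1\text{ and }\max_tS_t\le3\gamma]\le W(\varnothing)+4\gamma .$$

The proof is in Appendix A.1.

### 3.2 The hypothetical iteration

A *regularized problem* on a game is specified by rewards $\rho(u,a)$. Its tables are zero at terminal states. For such a table $V$ and a non-terminal node $u$, define
$$Q_V(u,a)=\rho(u,a)+\mathbb E_{u'\sim q(\cdot\mid u,a)}V(u'),\qquad \mathcal BV(u)=\ln\mathbb E_{a\sim\nu(\cdot\mid u)}e^{Q_V(u,a)},$$
$$\pi_V(a\mid u)=\nu(a\mid u)\,e^{Q_V(u,a)-\mathcal BV(u)},\qquad d_V=\mathcal BV-V .$$
Backward induction gives a unique table $V^*$ with $\mathcal BV^*=V^*$. We call $V$ a *subsolution* if $d_V\ge0$.

**Assumption 1.** The table $V_0$ is a subsolution, and for some $\kappa\ge1$ we have $Q_{V^*}(u,a)-V_0(u)\le\kappa$ for all $u,a$.

> **Algorithm 1: Hypothetical policy iteration.**
> For $l=0,1,\dots$, set $V_{l+1}=V_l^+$ at every node, where
> $$V^+(u)=V(u)+\mathbb E\sum_{u'}d_V(u').$$
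> The sum runs over the non-terminal nodes, including $u$, visited by a play of $\pi_V$ started at $u$.

**Lemma 2.** *Let $V$ be a subsolution and $Z=V^+-V$.*

1. *$V^+$ is a subsolution, and $V\le V^+\le V^*$. The expected total reward of $\pi_V$ from $u$ is at least $V^+(u)$.*
2. *If $V^*-V\le y$ everywhere, then $V^*-V^+\le y-1+e^{-y}$ everywhere. Hence, under Assumption 1, $V^*-V_l\le2^{-2^i}$ for $l=\lceil3\kappa\rceil+i$ and $i\ge0$.*
3. *If $Z\le1/2$ everywhere, then $U=V+\ln(1+2Z)$ satisfies $\mathcal BU\le U$.*

The proof is in Appendix A.2.

**Remark.** The rate in part 2 does not involve $T$. Part 3 turns an approximate solution into an exact inequality, which prevents the remaining error from accumulating over the rounds.

## 4 Efficient online implementation

Algorithm 1 updates exponentially many nodes, but a prover or monitor needs its output only along one transcript. In this section we assume that $\nu$ and $q$ can be sampled at every node. Cost is measured in samples and arithmetic operations.

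### 4.1 Recursive evaluation

A *$\delta$-evaluator* for a function $F$ is a randomized algorithm that, on every argument, returns $\hat F$ with $\mathbb E|\hat F-F|\le\delta$. We say that $F$ *reduces* to some other functions *with factor $M$* if, for every $\delta\in(0,1/2)$, it has a $\delta$-evaluator that uses $(M/\delta)^{O(1)}$ samples, operations and calls to $(\delta/M)$-evaluators of those functions.

At depth $i$ of a nested sequence of reductions, the requested accuracy is $\delta/M^i$. Reductions nested to depth $D$ therefore cost
$$(M^D/\delta)^{O(D)}.\tag{1}$$

**Lemma 3.** *Under Assumption 1, let $M$ be a sufficiently large fixed power of $Te^\kappa(1+\max|\rho|+\max|V_0|)$. For every subsolution $V\ge V_0$, the table $V^+$ reduces to $V$ and $\rho$ with factor $M$. The same resources suffice to sample $\pi_V(\cdot\mid u)$ within TV distance $\delta$.*

The proof is in Appendix A.3.

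### 4.2 Three certificates

The *cost* of a certificate is the cost of running $\Pi$ and of a $(\gamma^2/T)$-evaluator for $g_W$.

**Theorem 1.** *Let $0<\gamma\le1/4$ and $\lambda=\lceil(2+\ln(1/\gamma))/\gamma\rceil$. Every game has $\gamma$-certificates of each of the following costs:*
$$\text{(A)}\ \ (Te^\lambda)^{O(\lambda^2)},\qquad\text{(B)}\ \ (T/\gamma)^{O(T^2)},\qquad\text{(C)}\ \ \exp\big(O(\log^5(T/\gamma))\big).$$
*The algorithms access the game only through its samplers.*

Certificate (A) applies $3\lambda+1$ steps of Algorithm 1 to the payoff scaled by $\lambda$. Certificate (B) is a direct recursion on the rounds, as one would expect from the constant-round result of Chakraborty et al. (2026). Certificate (C) repeatedly applies Algorithm 1 to the gains of the previous table, halving the accuracy parameter each time. The proof is in Appendix A.4.

## 5 From protocols to one-way functions

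Fix a protocol, an input $x$, and $\gamma\ge1/\mathrm{poly}(n)$. Let $\mathsf{Sim}$ use $k$ coins, and let $\sigma$ be the law of its output. Set
$$s=\lceil\log_2(4T/\gamma)\rceil,\qquad k'=k+s+1,\qquad\eta=\frac{\gamma}{4Tk'},$$
$$N_0=\lceil2^{s+3}Tk'/\gamma\rceil,\qquad N=\lceil2N_0Tk'/\gamma\rceil .$$

### 5.1 The reference kernel

For a binary $(k+s)\times m$ matrix $H$, let $h_j(r)$ be the first $j$ bits of $Hr$ modulo 2. Define
$$f_x(\omega,t,j,H)=(t,j,H,u_t,h_j(r)),\qquad0\le t<T,\quad0\le j<k',$$
where $r$ and $u_t$ are read from $\mathsf{Sim}(x;\omega)$.

Apply Fact 1 to obtain $\varphi_x$ and $\mathsf{Inv}$. Call an oracle $I$ *good* for $x$ if it inverts $\varphi_x$ with probability at least $1/2$. Each pair $(t,j)$ has inverse-polynomial probability. We can therefore choose the polynomial in Fact 1 so that, for good $I$, the algorithm $\mathsf{Inv}^I$ is an $\eta$-sampler conditionally on each pair.

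To sample $\nu(\cdot\mid u)$ at depth $t$, run $\mathsf{Inv}^I$ on $(t,0,H,u,\text{empty string})$ with fresh $H$ and fresh coins. Return the next prover message in the simulation that it finds. For good $I$,
$$\mathbb E_{u_t\sim\sigma}\,\mathrm{TV}\big(\nu(\cdot\mid u_t),\ \sigma(a_{t+1}=\cdot\mid u_t)\big)\le\eta.\tag{2}$$

### 5.2 A model of the verifier

Given a transcript $u$, the verifier's coins are uniform on $C(u)$. This set may be hard to sample, so we restrict it to coins that the inverter can recover.

A *seed* $\zeta$ consists of a uniform matrix $H$, one random tape for $\mathsf{Inv}^I$, and $N_0$ uniform *probes* in $\{0,1\}^j$ for each level $j<k'$.

Let $u$ have depth $0<t<T$. To *decode* $z\in\{0,1\}^j$ at $u$, run $\mathsf{Inv}^I$ on $(t,j,H,u,z)$ with the fixed tape, and read the coins $r$ from the resulting simulation. Return $r$ if $r\in C(u)$ and $h_j(r)=z$, and fail otherwise. Let $F_j(u)$ be the set of possible results. Decoding is a bijection from the strings on which it succeeds to $F_j(u)$.

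Call level $j$ *active* at $u$ if one of its probes decodes successfully. Define
$$E(u)=\bigcup_{j\text{ active}}F_j(u),\qquad\beta(u)=2^{1+\max\{j\,:\,j\text{ active}\}},$$
with $\beta(u)=0$ if no level is active. At the root and at depth $T$, set $E(u)=C(u)$, and set $\beta(\varnothing)=2^m$. Finally, let $A(u)$ be the intersection of the sets $E(u')$ over all prefixes $u'$ of $u$, including $u$.

Membership in these sets can be tested in polynomial time with oracle $I$. At a non-terminal node, we can also run a *trial* that returns each element of $A(u)$ with probability exactly $1/\beta(u)$ and otherwise fails. At the root, the trial draws uniform coins. Elsewhere, it draws a uniform index among $\beta(u)$ indices, which include one for each pair $(j,z)$ with $j$ active. It decodes that pair and returns the result $r$ if $r\in A(u)$ and $j$ is the least active level with $r\in F_j(u)$.

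**Lemma 4.** *For every oracle $I$ and non-terminal node $u$, we have $\mathbb E_\zeta\,\beta(u)\le2N_0k'|C(u)|$. If $I$ is good, a simulated view satisfies $r\in A(u_T)$ with probability at least $1-\gamma$, over the view and the seed.*

The proof is in Appendix A.5.

We now define the kernel $q(\cdot\mid u,a)$. Run up to $N$ trials at $u$, and move to $\bot$ if all fail. Otherwise, compute the verifier's reply $b$ from the first $r$ found. Move to $(u,a,b)$ if $r\in E(u,a,b)$, and to $\bot$ if not.

**Lemma 5.** *For every oracle, seed, prover and node $w$ of depth $T$,*
$$\Pr_{\rm game}[w]\le\Pr_{\rm real}[w\text{ occurs and }r\in A(w)].$$
*If the prover does not depend on the seed, then the differences between the two sides, summed over $w$, have expectation at most $\gamma$ over the seed.*

The proof is in Appendix A.6.

### 5.3 The prover and the monitor

Each seed defines a game, and Theorem 1 gives a $\gamma$-certificate $(W,\Pi)$ for it.

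> **Algorithm 2: Cheating prover $\mathsf P^*$.** Draw a seed and run $\Pi$.
>
> **Algorithm 3: Monitor $\mathsf D$.** Given a view, draw a seed and reject if $r\notin A(u_T)$. Evaluate the $T$ gains along the transcript with accuracy $\gamma^2/T$. Accept if all estimated partial sums are at most $2\gamma$.

**Theorem 2.** *Let $I$ be good for $x$. Then $\mathsf D$ accepts $\mathsf{Sim}(x)$ with probability at least $1-4\gamma$. Moreover, for every prover $\mathsf P$, efficient or not,*
$$\Pr[\text{the verifier accepts }\mathsf P\text{ and }\mathsf D\text{ accepts the view}]\le\Pr[\text{the verifier accepts }\mathsf P^*]+7\gamma .$$
*For every oracle $I$, both algorithms run in time $\mathrm{poly}(n)$ times the cost of the certificate.*

The proof is in Appendix A.7.

**Theorem 3.** *The following hold in each of the regimes (A), (B) and (C).*

1. *If a hard language has an honest-verifier zero-knowledge argument, then auxiliary-input one-way functions exist.*
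2. *If every NP language has such an argument and some NP language is hard, then one-way functions exist.*

The proof is in Appendix A.8. One-way functions imply both the hardness of NP and zero-knowledge proofs for NP, by the results cited in Section 1. We therefore obtain the following equivalence.

**Corollary 1.** *Fix positive constants with $\epsilon_c+\epsilon_s+\epsilon_z<1$. One-way functions exist if and only if $\mathrm{NP}\not\subseteq\mathrm{ioP/poly}$ and every NP language has an honest-verifier zero-knowledge argument with these errors.*

## 6 Conclusion

For constant errors, the threshold at which zero-knowledge implies one-way functions is $\epsilon_c+\epsilon_s+\epsilon_z=1$, regardless of the number of rounds or the privacy of the coins. The reduction is polynomial because its recursion follows the iterations of an optimization method, and their number depends only on the gap. Whether the quasi-polynomial bound for inverse-polynomial gaps can be made polynomial remains open.

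## Appendix A: Proofs of main-text results

We use Ville's inequality: a nonnegative supermartingale starting at 1 ever reaches $c$ with probability at most $1/c$. We also use $y(1-y)^N\le1/N$ for $y\in[0,1]$.

### A.1 Proof of Lemma 1

Let the filtration at time $t$ contain the play through $a_{t+1}$, and freeze the play at terminal states. Then $W(u_t)-S_t$ is a martingale.

Let $\tau$ be the first $t$ at which $u_t$ is terminal or $S_{t+1}>3\gamma$. This is a bounded stopping time, and $S_\tau\le3\gamma$. Hence $\mathbb E\,W(u_\tau)\le W(\varnothing)+3\gamma$. On the event in the lemma, $W(u_\tau)=1$. Elsewhere, $W(u_\tau)\ge-\gamma$. The claim follows. ∎

### A.2 Proof of Lemma 2

For a table $X$, write $\bar X(u,a)=\mathbb E_{u'\sim q(\cdot\mid u,a)}X(u')$. The definitions give
$$\mathcal B(V+X)(u)=\mathcal BV(u)+\ln\mathbb E_{a\sim\pi_V}e^{\bar X(u,a)},\qquad Z(u)=d_V(u)+\mathbb E_{a\sim\pi_V}\bar Z(u,a).\tag{3}$$

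*Part 1.* We have $Z\ge0$ because $d_V\ge0$. By (3) and Jensen's inequality,
$$\mathcal BV^+\ge\mathcal BV+\mathbb E_{\pi_V}\bar Z=V^+ .$$
So $V^+$ is a subsolution. Every subsolution is at most $V^*$, by backward induction and the monotonicity of $\mathcal B$. Also,
$$V^+(u)=\mathbb E_{a\sim\pi_V}Q_{V^+}(u,a)-\mathrm{KL}\big(\pi_V(\cdot\mid u)\,\|\,\nu(\cdot\mid u)\big).$$
Dropping the nonnegative KL term and unrolling gives the bound on the reward.

*Part 2.* Let $X=V^*-V$, which takes values in $[0,y]$, and let $h(z)=e^{-y}(e^z-1)$. The function $h$ is convex, with $0\le h'\le1$ on $[0,y]$. We prove $Z\ge h(X)$ by backward induction. Both sides are zero at terminal states.

At a non-terminal node, the first identity in (3) gives $\mathbb E_{\pi_V}e^{\bar X}=e^{X-d_V}$. In particular $X-d_V\ge0$. The induction hypothesis and convexity give $\bar Z\ge h(\bar X)$. Therefore
$$Z\ge d_V+\mathbb E_{\pi_V}h(\bar X)=d_V+h(X-d_V)\ge h(X).$$
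Since $z-h(z)$ is nondecreasing on $[0,y]$,
$$V^*-V^+=X-Z\le y-h(y)=y-1+e^{-y}.$$
Assumption 1 gives $V^*-V_0\le\kappa$. Each step lowers the bound by more than $1/3$ while it is at least $1/2$. Each step also maps $y$ to at most $y^2/2$. This proves the rate.

*Part 3.* By (3) and the concavity of the logarithm,
$$\mathcal BU\le\mathcal BV+\ln\big(1+2\,\mathbb E_{\pi_V}\bar Z\big)=V+d_V+\ln\big(1+2(Z-d_V)\big).$$
We have $0\le Z-d_V\le Z\le1/2$, and $\ln(1+2z)$ has derivative at least 1 on $[0,1/2]$. The right side is thus at most $V+\ln(1+2Z)=U$. ∎

### A.3 Proof of Lemma 3

Since $V_0\le V\le V^*$, the function $\alpha(u,a)=Q_V(u,a)-V(u)$ is at most $\kappa$, and $0\le d_V\le\kappa$. All values of $V$ are bounded in absolute value by $T\max|\rho|+\max|V_0|$. We clip every estimate to the known range of its target, which cannot increase its error.

Averaging over samples from $q$ gives an $O(\delta')$-evaluator for $\alpha$ from $(M/\delta')^{O(1)}$ calls to $\delta'$-evaluators of $V$ and $\rho$.

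Next, $e^{d_V(u)}=\mathbb E_\nu e^{\alpha(u,a)}$. The exponential is $e^\kappa$-Lipschitz on $(-\infty,\kappa]$, and the logarithm is 1-Lipschitz on $[1,e^\kappa]$. Averaging over samples from $\nu$ thus evaluates $d_V$ with error $O(e^\kappa\delta')$.

To sample $\pi_V$, draw $a\sim\nu$ and keep it with probability $e^{\alpha(u,a)-\kappa}$. With exact values, the expected number of attempts is at most $e^\kappa$. An attempt using the estimate of $\alpha$ can be coupled to an exact attempt with failure probability $O(\delta')$. Cutting off after $\lceil2e^\kappa/\delta\rceil$ attempts gives TV error at most $\delta/2+O(e^\kappa\delta')$.

Finally, $V^+(u)-V(u)$ is the mean of a sum in $[0,T\kappa]$. Average the estimated sum over $O((T\kappa/\delta)^2)$ plays. In each play, sample every move within TV distance $c\delta/(T^2\kappa)$ and evaluate every $d_V$ with error $c\delta/T$, for a small constant $c$. All these requirements are met with $\delta'=\delta/M$. ∎

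### A.4 Proof of Theorem 1

In each construction, $W$ is set to $R$ at terminal states. The function $g_W$ reduces to $W$ by averaging.

**Certificate (A).** Let $\rho(u,a)$ be zero before the last round. In the last round, let it be $\lambda$ times the probability of payoff 1 under $q(\cdot\mid u,a)$. Assumption 1 holds with $V_0=0$ and $\kappa=\lambda$.

Take $V=V_{3\lambda}$. By Lemma 2, $Z=V^+-V\le1/2$, so $U=V+\ln(1+2Z)$ satisfies $\mathcal BU\le U$. Set $W=U/\lambda\in[0,2]$ at non-terminal nodes. Then
$$\lambda g_W(u,a)=Q_U(u,a)-U(u),\qquad\text{so}\qquad\mathbb E_\nu e^{\lambda g_W(u,a)}\le1 .$$
Thus $e^{\lambda S_t}$ is a supermartingale on every $\nu$-path, and $\Pr[\max_tS_t>\gamma]\le e^{-\lambda\gamma}\le\gamma$.

The expected payoff of $\pi_V$ is at least
$$V^+(\varnothing)/\lambda\ge W(\varnothing)-1/\lambda\ge W(\varnothing)-\gamma/2 .$$
Let $\Pi$ sample $\pi_V$ within TV distance $\gamma/(2T)$ in each round. By Lemma 3, the reductions have depth $O(\lambda)$ and factor $(Te^\lambda)^{O(1)}$. The cost follows from (1).

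**Certificate (B).** Let $\theta=\gamma/T$ and $K=\lceil\ln(2/\theta)/\theta\rceil$. Define $W\in[0,1]$ backward by
$$W(u)=\mathbb E\max_{i\le K}\bar W(u,a^{(i)}),$$
where the $a^{(i)}$ are independent samples from $\nu(\cdot\mid u)$.

Let $p=\Pr_\nu[g_W(u,a)>\theta]$. Then $W(u)\ge(W(u)+\theta)(1-(1-p)^K)$. This gives $(1-p)^K\ge\theta/2$, and so $p\le\theta$. On a $\nu$-path, all $T$ gains are therefore at most $\theta$ with probability at least $1-\gamma$.

The prover $\Pi$ draws $K$ messages, evaluates $\bar W$ on each with error $\theta/(2K)$, and sends the one with the largest estimate. Its expected gain in each round is at least $-\theta$. Its expected payoff $W(\varnothing)+\mathbb E\,S_T$ is thus at least $W(\varnothing)-\gamma$. The reductions have depth $O(T)$ and factor $(T/\gamma)^{O(1)}$.

**Certificate (C).** Set
$$J=\lceil\log_2(1/\gamma)\rceil,\qquad\Lambda=\lceil\ln(2TJ/\gamma)\rceil,\qquad\Delta_j=2^{-j},\qquad\lambda_j=(\Lambda+1)/\Delta_{j+1}.$$
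A *window* is a set of consecutive rounds. We construct tables $W_0,\dots,W_J$, equal to $R$ at terminal states, and provers $\Pi_0,\dots,\Pi_J$. Writing $g_j=g_{W_j}$, we maintain three properties:

- (a) $W_j\ge-\Delta_j$.
- (b) Started at any node $u$, the prover $\Pi_j$ has expected payoff at least $W_j(u)$. In particular, $W_j\le1$.
- (c) On every $\nu$-path, with probability at least $1-jTe^{-\Lambda}$, the sum of $g_j$ over every window is at most $\Delta_j$.

These hold for $W_0=0$ at non-terminal nodes and $\Pi_0=\nu$.

*Clipping the gains.* Given $W_j$, set $\psi(\varnothing)=0$ and define
$$\tilde g(u,a)=\min\{g_j(u,a),\ \Delta_j-\psi(u)\},\qquad\psi(u,a,b)=\max\{0,\ \psi(u)+\tilde g(u,a)\}.$$
Then $0\le\psi\le\Delta_j$. The sum of $\tilde g$ over a window is at most the increase of $\psi$ over it, and hence at most $\Delta_j$.

Suppose that all window sums of $g_j$ along a transcript are at most $\Delta_j$. Then $\tilde g=g_j$ along it. Indeed, by induction, $\psi(u_t)$ is the largest sum of $g_j$ over a possibly empty window ending at $t$, so the minimum is always attained by its first term.

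*The next table.* Add an action $\mathsf{stop}$ that leads to $\bot$. Use the reference kernel that stops with probability $p=1/(2T)$ and otherwise samples $\nu$. Take the rewards
$$\rho(u,a)=\lambda_j\tilde g(u,a),\qquad\rho(u,\mathsf{stop})=\lambda_j\max\{0,-W_j(u)\}.$$
Let $Y$ be the solution $V^*$ of this regularized problem, and set $W_{j+1}=W_j+Y/\lambda_j$. The prover $\Pi_{j+1}$ follows $\pi_Y$ until it chooses $\mathsf{stop}$, and then follows $\Pi_j$ from the current node.

For (a), the stop action gives $Y(u)\ge\rho(u,\mathsf{stop})-\ln(2T)$. Hence
$$W_{j+1}\ge-\ln(2T)/\lambda_j\ge-\Delta_{j+1}.$$

For (b), let $v$ be the node where $\pi_Y$ stops, or the terminal state it reaches. If it stops, the expected payoff from there is at least $\max\{W_j(v),0\}=W_j(v)+\rho(v,\mathsf{stop})/\lambda_j$. Otherwise the payoff is $W_j(v)$. Also,
$$\mathbb E\,W_j(v)=W_j(u)+\mathbb E\sum g_j\ge W_j(u)+\mathbb E\sum\tilde g .$$
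The expected payoff is thus at least $W_j(u)$ plus $1/\lambda_j$ times the expected total reward of $\pi_Y$. That reward is at least $Y(u)$, by Lemma 2 with $V=Y$.

For (c), put $\alpha(u,a)=Q_Y(u,a)-Y(u)$. The equation $\mathcal BY=Y$ gives $(1-p)\,\mathbb E_\nu e^{\alpha}\le1$, and we have $-T\ln(1-p)\le1$. Apply Ville's inequality to the products of $(1-p)e^{\alpha}$ from each starting round. Except with probability $Te^{-\Lambda}$, every window sum of $\alpha$ is at most $\Lambda+1$. On the event in (c) for $j$, we have $\tilde g=g_j$, and hence $\lambda_jg_{j+1}=\alpha$ along the path. This proves (c) for $j+1$.

Take $W=W_J$. Since $\Delta_J\le\gamma$ and $JTe^{-\Lambda}\le\gamma$, it has the required range and satisfies condition 2 of Definition 2. Running $\Pi_J$ takes at most $T+J$ samples from the policies $\pi_Y$ and $\nu$. Drawing each within TV distance $\gamma/(T+J)$ gives condition 1.

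*Cost.* In each regularized problem, take $V_0=-\ln(2T)$ at non-terminal nodes. This is a subsolution because of the stop action. Along any continuation, the total reward is at most $2\lambda_j\Delta_j=4(\Lambda+1)$. So Assumption 1 holds with $\kappa=5(\Lambda+1)$.

The rewards have absolute value $O(\Lambda/\gamma)$. They are Lipschitz functions of $W_j(u)$ and of the at most $T$ gains along the transcript, so they reduce to $W_j$. All reductions have factor $M=(T/\gamma)^{O(1)}$.

To evaluate $Y$, evaluate $V_L$ with $L=c\Lambda$ for a large absolute constant $c$. The total depth is $D=O(cJ\Lambda)$, so every requested accuracy is at least $\exp(-O(c\Lambda^3))$. By Lemma 2, the error $Y-V_L$ is doubly exponentially small in $c\Lambda$, and is below half of each requested accuracy when $c$ is large. By (1), the cost is $M^{O(D^2)}=\exp(O(\log^5(T/\gamma)))$. ∎

### A.5 Proof of Lemma 4

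The first claim is immediate at the root. At another non-terminal node, fix $H$ and the tape. Level $j$ is active with probability at most $N_0|F_j(u)|2^{-j}$. Hence
$$\mathbb E\,\beta(u)\le\sum_j2^{j+1}N_0|F_j(u)|2^{-j}\le2N_0k'|C(u)| .$$

For the second claim, fix $0<t<T$ and draw $(r,u)=(r,u_t)$ from the simulator. Let
$$j(r,u)=s+\lceil\log_2(1/\sigma(r\mid u))\rceil .$$
Then $j=j(r,u)$ is less than $k'$, and $2^{s-j}\le\sigma(r\mid u)<2^{s+1-j}$. We bound the two ways in which $r\notin E(u)$ can occur.

First, $r$ may fail to lie in $F_j(u)$. An exact sampler, given $(t,j,H,u,h_j(r))$, returns coins with law $\sigma(\cdot\mid u)$ conditioned on the hash value. Distinct coins collide with probability $2^{-j}$ over $H$. The exact sampler therefore returns coins other than $r$ with probability at most $2^{-j}/\sigma(r\mid u)\le2^{-s}$. Replacing it by $\mathsf{Inv}^I$ adds at most $\eta$ for each level. So this case has probability at most $2^{-s}+k'\eta$.

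Second, $r$ may lie in $F_j(u)$ while level $j$ is inactive. Fix $u$, $H$, the tape and a level $j$, and let $y=|F_j(u)|2^{-j}$. The coins $r\in F_j(u)$ with $j(r,u)=j$ have conditional mass at most $2^{s+1}y$. The level is inactive with probability $(1-y)^{N_0}$, independently of $r$. Summing over levels, this case has probability at most $k'2^{s+1}/N_0$.

Each of the three terms is at most $\gamma/(4T)$. A union bound over $t$ completes the proof. ∎

### A.6 Proof of Lemma 5

Let $\pi(u)$ be the probability that the prover sends its messages in $u$ when given the replies in $u$. In the real interaction, $u$ occurs with $r\in A(u)$ with probability $\pi(u)|A(u)|2^{-m}$.

If $A(u)=\emptyset$, the game moves from $u$ to $\bot$; in this case set $p(u)=1$. Otherwise all $N$ trials fail with probability $p(u)=(1-|A(u)|/\beta(u))^N$, and
$$q\big((u,a,b)\mid u,a\big)=(1-p(u))\,\frac{|A(u,a,b)|}{|A(u)|}.$$
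Multiplying along $w$, and using $|A(\varnothing)|=2^m$, gives
$$\Pr_{\rm game}[w]=\pi(w)|A(w)|2^{-m}\prod_{t<T}(1-p(u_t)).$$
This proves the inequality. The sum of the differences is at most
$$\sum_{t<T}\ \sum_{u\text{ of depth }t}\pi(u)|A(u)|2^{-m}p(u)\le\frac1N\sum_{t<T}\ \sum_{u\text{ of depth }t}\pi(u)\beta(u)2^{-m}.$$
At each depth, $\sum_u\pi(u)|C(u)|2^{-m}=1$. If $\pi$ does not depend on the seed, Lemma 4 bounds the expectation of the right side by $2N_0k'T/N\le\gamma$. ∎

### A.7 Proof of Theorem 2

For any view and seed, the errors in the $T$ estimated gains have expected total at most $\gamma^2$. So all estimated partial sums are within $\gamma$ of the true ones, except with probability $\gamma$.

Consider a simulated view. By Lemma 4, the membership test fails with probability at most $\gamma$. Replace each simulated prover message by a sample from $\nu$, keeping the simulator's conditional laws for the replies and defining them arbitrarily off its support. The result is a $\nu$-path. By (2) and a step-by-step coupling, it is within TV distance $T\eta\le\gamma$ of the simulated transcript. Definition 2 now shows that $\max_tS_t>\gamma$ has probability at most $2\gamma$. Adding the estimation failure gives the first claim.

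Now consider any prover $\mathsf P$. If the verifier and monitor both accept and the estimates are accurate, then $b_T=1$, $r\in A(u_T)$ and $\max_tS_t\le3\gamma$. The prover does not depend on the monitor's seed. By Lemmas 5 and 1, this event has probability at most $\mathbb E_\zeta W(\varnothing)+5\gamma$. Thus both accept with probability at most $\mathbb E_\zeta W(\varnothing)+6\gamma$.

For each seed, Lemma 5 shows that the real verifier accepts $\Pi$ with probability at least its expected payoff in the game. Hence $\mathsf P^*$ is accepted with probability at least $\mathbb E_\zeta W(\varnothing)-\gamma$, which gives the second claim.

Both kernels can be sampled in polynomial time with oracle $I$. The arithmetic needs precision only logarithmic in the cost. This gives the running time. ∎

### A.8 Proof of Theorem 3

Replace $\Gamma$ by a constant or inverse-polynomial lower bound, according to the regime, and take $\gamma=\Gamma/22$. Use the certificate of Theorem 1 that matches the regime. If $I$ is an efficient circuit, then so are $\mathsf P^*$ and $\mathsf D$.

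*A decision procedure.* Run $\mathsf P^*$ against the verifier $O(n/\Gamma^2)$ times. Accept $x$ if the fraction of accepting runs exceeds $\epsilon_s+\Gamma/4$, where this threshold is given as advice.

If $x\notin\mathcal L$, soundness bounds the success probability of $\mathsf P^*$ by $\epsilon_s$.

If $x\in\mathcal L$ and $I$ is good for $x$, then Theorem 2 and zero-knowledge show that $\mathsf D$ accepts the honest view with probability at least $1-4\gamma-\epsilon_z$. By completeness, the verifier and monitor both accept with probability at least $1-\epsilon_c-\epsilon_z-4\gamma$. By Theorem 2, $\mathsf P^*$ succeeds with probability at least
$$1-\epsilon_c-\epsilon_z-11\gamma\ge\epsilon_s+\Gamma/2 .$$
For large $n$, the procedure therefore errs with probability at most $2^{-2n}$ on every $x$ for which $I$ is good.

*Part 1.* Suppose that $\varphi_x$ is not auxiliary-input one-way. Then, for infinitely many $n$, an efficient circuit is good for all $x\in\{0,1\}^n$. At these lengths we can fix the coins of the decision procedure so that it is correct on all inputs. So $\mathcal L$ is not hard.

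*Part 2.* Suppose that one-way functions do not exist. Let $\mathcal L\in\mathrm{NP}$, and let $\varphi_x$ be the family for its protocol. Take $G_x$ from Fact 2, and let $\mathcal L'$ be the union of the ranges of all the $G_x$. Then $\mathcal L'\in\mathrm{NP}$, and it contains at most $1/8$ of the strings of length $\ell'(n)$. Let $\varphi'_y$ be the family for the protocol of $\mathcal L'$.

Consider the map $(y,\omega)\mapsto(y,\varphi'_y(\omega))$ with $|y|=\ell'(n)$. By Yao's amplification, a polynomial-size circuit $I'$ inverts it with probability at least $0.99$ for infinitely many $n$. Fix a large such $n$. For at least a $0.9$ fraction of the strings $y$, the circuit inverts $\varphi'_y$ with probability at least $0.9$.

Define a test on $y$ as follows. Estimate the probability that $I'$ inverts $\varphi'_y$, with error at most $0.1$ except with exponentially small probability. If the estimate is below $0.7$, output 1. Otherwise, output the answer of the decision procedure for $\mathcal L'$ with oracle $I'$.

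On every $y\in\mathcal L'$, the test outputs 1 with probability $1-o(1)$. Indeed, if $I'$ is not good for $y$, the estimate detects this, and if it is good, the decision procedure is correct. On a uniform $y$, the test outputs 0 with probability at least $0.9-1/8-o(1)$.

The test therefore distinguishes the output of $G_x$ from uniform with advantage at least $1/2$, for every $x\in\{0,1\}^n$. Fact 2 gives an efficient circuit that is good for all these $x$. By the argument of part 1, $\mathcal L$ is not hard. Since $\mathcal L\in\mathrm{NP}$ was arbitrary, this contradicts the hypothesis. ∎
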